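\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Met}{\mathrm{Met}}
\newcommand{\PSC}{\mathrm{PSC}}
\newcommand{\Metq}{\overline{\mathrm{Met}}_{\lambda}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\tH}{\widetilde{\mathcal H}}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Equivariant positive scalar curvature beyond dimension three}
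\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act effectively on a closed connected manifold of any dimension. We prove that the space of $G$-invariant metrics of positive scalar curvature (PSC) is contractible whenever the identity component of $G$ is non-abelian. For all other groups we reduce the homotopy type of this space to a spectral condition on the orbit space. This extends the theorem of Chow and Li from three-manifolds to large classes of actions of cohomogeneity three. In particular, the space is empty or contractible for every infinite $G$ acting on a closed orientable four-manifold with $b_1=0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension at least two, and let $G$ be a compact Lie group, with identity component $G_0$, acting smoothly and effectively on $M$. We write $\Met(M,G)$ for the space of $G$-invariant metrics with the $C^\infty$ topology, and $\Met_{\PSC}(M,G)$ for the subspace where the scalar curvature is positive. A trivial group is dropped from the notation. Contractible spaces are understood to be nonempty.

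This paper concerns the homotopy type of $\Met_{\PSC}(M,G)$.

In dimension three, Marques \cite{Ma} proved that the moduli space of PSC metrics is path-connected, and Bamler--Kleiner \cite{BK} proved that $\Met_{\PSC}(M)$ is empty or contractible. Chow and Li carried out the latter argument equivariantly.

\begin{theorem}[Chow--Li \cite{CL}]\label{thm:CL}
If $M$ is orientable and $\dim M=3$, then $\Met_{\PSC}(M,G)$ is empty or contractible.
\end{theorem}

Without symmetry this fails in dimension four. Ruberman \cite{Ru} found four-manifolds for which $\Met_{\PSC}(M)$ is disconnected, and a recent preprint of Kang--Park--Taniguchi \cite{KPT} shows that $S^4$ is one of them.

With symmetry, there are two existence theorems valid in all dimensions. Lawson--Yau \cite{LY} constructed PSC metrics when $G_0$ is non-abelian; see \cite{CSS} for a proof by Cheeger deformation. Wiemeler \cite{Wi} constructed them when a central circle has a fixed component of codimension two. B\"ar--Hanke \cite{BH} strengthened the second theorem: $\Met_{\PSC}(M,G)$ is contractible if a \emph{normal} circle subgroup has such a component. That is the closest earlier result to ours. We know of no corresponding theorem under the hypothesis of Lawson and Yau.

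Our main theorem supplies one, removes the normality assumption, and extends Theorem \ref{thm:CL} from dimension three to cohomogeneity three, under the topological conditions below.

\begin{theorem}\label{thm:main}
Let $M$ have any dimension $n\ge2$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $G_0$ is non-abelian, then $\Met_{\PSC}(M,G)$ is contractible.
\item If some circle subgroup of $G$ has a fixed component of codimension two, then $\Met_{\PSC}(M,G)$ is contractible.
\item $\Met_{\PSC}(M,G)$ is empty or contractible in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\dim M/G\le2$;
\item $\dim M/G=3$, all isotropy groups are finite, and the orbifold $M/G$ is good, that is, covered by a manifold;
\item $\dim M/G=3$, $M$ is orientable, $b_1(M)=0$, and no isotropy group of $G_0$ is isomorphic to $\Z_2\times\Z_2$.
\end{enumerate}
\end{enumerate}
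\end{theorem}

\begin{remark}
An action on a three-manifold falls under (3a) if $G$ is infinite and under (3b) if $G$ is finite, so Theorem \ref{thm:main} contains Theorem \ref{thm:CL}. The finite-group case of Theorem \ref{thm:CL} is an input to (3b) and (3c). Parts (1), (2) and (3a) do not use it.
\end{remark}

In dimension four, no hypothesis on the action is needed once $G$ is infinite. We count $S^3$ as a lens space.

\begin{theorem}\label{thm:four}
Let $M$ be an orientable four-manifold containing no non-separating smoothly embedded lens space; for instance, let $b_1(M)=0$. If $\dim G>0$, then $\Met_{\PSC}(M,G)$ is empty or contractible.
\end{theorem}

The proofs use Perelman's invariant $\lambda(g)$, the lowest eigenvalue of $-4\Delta_g+R_g$ \cite{Pe}. Replacing the condition $R_g>0$ by $\lambda(g)>0$ does not change the homotopy type of the space of metrics. This is due to Antonelli--Frenck--Hanke \cite{AFH}, following Li--Mantoulidis \cite{LM}. Our starting point is that $\lambda$ is monotone along the Cheeger deformation $g_t$ of an invariant metric, and that
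\[
\lambda(g_t)\ge\lambda(g)+t/4\qquad\text{if $G_0$ is non-abelian.}
\]
When $G_0$ is a torus, we compute the limit instead. Let $M^\circ\subset M$ be the set of points with finite isotropy, and let $\bar g$ be the quotient metric on the orbifold $M^\circ/G$. Let $\lambda(\bar g)$ be the bottom of the Dirichlet spectrum of $-4\Delta_{\bar g}+R_{\bar g}$.

\begin{theorem}\label{thm:red}
If $G_0$ is a torus, then $\lambda(g_t)\nearrow\lambda(\bar g)$ as $t\to\infty$, and the inclusion
\[
\Met_{\PSC}(M,G)\hookrightarrow\Metq(M,G):=\{g\in\Met(M,G):\lambda(\bar g)>0\}
\]
is a homotopy equivalence. If moreover $M^\circ=M$ and $\dim M/G\ge2$, then $\Met_{\PSC}(M,G)\simeq\Met_{\PSC}(M/G)$.
\end{theorem}

This extends B\'erard-Bergery's existence criterion for free circle actions \cite{BB}.

\begin{remark}
Cohomogeneity three cannot be raised to four in (3b). For a four-manifold $X$, Theorem \ref{thm:red} gives $\Met_{\PSC}(X\times T^k,T^k)\simeq\Met_{\PSC}(X)$, which may be disconnected. On the other hand, we do not settle all actions of cohomogeneity three. Our method leaves open the actions with $G_0$ a torus, not covered by (2), for which $M^\circ/G_0$ contains a non-separating bad sphere, or for which infinite isotropy and isotropy $\Z_2\times\Z_2$ both occur.
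\end{remark}

Section 2 proves the monotonicity formula. Section 3 proves Theorem \ref{thm:red} and treats fixed sets of codimension two. Section 4 deals with isolated singular orbits in cohomogeneity three, by sliding them together until the quotient is close to a good orbifold. Section 5 deduces Theorems \ref{thm:main} and \ref{thm:four}. Appendix A contains three lemmas on the condition $\lambda>0$ that are used throughout.

\section{Equivariant monotonicity formula}

Let $(Y,h)$ be a Riemannian orbifold, not necessarily compact. For compactly supported Lipschitz functions $v$, set
\[
Q_h(v)=\int_Y\bigl(4|\nabla v|^2+R_hv^2\bigr)\,dv_h,\qquad
\lambda(h)=\inf_{\|v\|_{L^2}=1}Q_h(v).
\]
We say that \textbf{$Q_h\ge W$ on $U$} if $Q_h(v)\ge\int Wv^2\,dv_h$ for all $v$ with compact support in $U$. For smooth $w>0$, integration by parts gives
\begin{equation}\label{eq:ground}
Q_h(wu)=\int_Y\Bigl(4|\nabla u|^2+\Bigl(R_h-\frac{4\Delta w}{w}\Bigr)u^2\Bigr)w^2\,dv_h.
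\end{equation}
For closed $Y$, let $\Met_\lambda(Y,G)$ be the space of invariant metrics with $\lambda>0$. It is an open subset of a Fr\'echet space, as is $\Met_{\PSC}(Y,G)$. Weak homotopy equivalences between such sets are homotopy equivalences \cite{Pa}. A \textbf{family} always has a compact parameter space and is continuous in $C^\infty_{\mathrm{loc}}$.

Fix an $\mathrm{Ad}(G)$-invariant inner product on the Lie algebra $\mathfrak g=\mathfrak z\oplus[\mathfrak g,\mathfrak g]$ that equals minus the Killing form on $[\mathfrak g,\mathfrak g]$. Let $X_a$ be the vector fields on $M$ generated by an orthonormal basis adapted to this splitting.

\begin{definition}[Cheeger deformation \cite{Ch}]
For $g\in\Met(M,G)$ and $t\ge0$, define $g_t\in\Met(M,G)$ by
\[
g_t^{-1}=g^{-1}+t\sum_aX_a\otimes X_a.
\]
\end{definition}

Define the invariant function $f_t$ by $e^{-f_t}dv_{g_t}=dv_g$, and let
\[
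S_t=R_{g_t}+2\Delta_{g_t}f_t-|\nabla f_t|^2_{g_t}
\]
be Perelman's weighted scalar curvature. Thus $S_0=R_g$. If $u$ is invariant, then $|\nabla u|_{g_t}=|\nabla u|_g$. The first eigenfunction is invariant, so \eqref{eq:ground} with $w=e^{-f_t/2}$ gives
\begin{equation}\label{eq:ray}
\lambda(g_t)=\min\Bigl\{\int_M\bigl(4|\nabla u|_g^2+S_tu^2\bigr)dv_g:\ u\text{ invariant},\ \int_Mu^2dv_g=1\Bigr\}.
\end{equation}
On the right, only $S_t$ depends on $t$.

\begin{proposition}\label{prop:mono}
With the norm and connection of $g_t$,
\[
\partial_tS_t=\sum_a|\nabla X_a|^2.
\]
If $G_0$ is non-abelian, the right side is at least $1/4$ everywhere.
\end{proposition}

\begin{proof}
If $\dot g=k$ and the measure $e^{-f}dv$ is fixed, then $\dot f=\frac12\operatorname{tr}k$. The standard variation formulas for $R$ and $\Delta$ give
\[
\dot S=\dv\dv k-\langle k,\Ric+2\nabla^2f\rangle-2(\dv k)(\nabla f)+k(\nabla f,\nabla f).
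\]
This is linear in $k$, and $\partial_tg_t=-\sum_aX_a^\flat\otimes X_a^\flat$. So take $k=-X^\flat\otimes X^\flat$, where $X$ is a Killing field with $Xf=0$. Then $\dv X=0$ and $\nabla_XX=-\frac12\nabla|X|^2$. Hence
\[
\dv k=\tfrac12d|X|^2,\qquad \nabla^2f(X,X)=\tfrac12\langle\nabla|X|^2,\nabla f\rangle,\qquad k(\nabla f,\nabla f)=0,
\]
and the terms containing $f$ cancel. What remains is $\frac12\Delta|X|^2+\Ric(X,X)$, which equals $|\nabla X|^2$ by Bochner's formula.

For the second assertion, let the indices run over the basis of $[\mathfrak g,\mathfrak g]\ne0$. By our normalization, the structure constants satisfy $\sum_{a,b}c_{abc}c_{abd}=\delta_{cd}$. Therefore
\[
\sum_c|X_c|^2=\sum_{a,b}|[X_a,X_b]|^2=\sum_{a,b}|\nabla_{X_a}X_b-\nabla_{X_b}X_a|^2
\le4\sum_a|X_a|^2\sum_b|\nabla X_b|^2.
\]
The $X_c$ are nonzero Killing fields because the action is effective. So $\sum_c|X_c|^2>0$ on a dense set, and the bound follows everywhere by continuity.
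\end{proof}

Together with \eqref{eq:ray}, this proves the following.

\begin{corollary}\label{cor:mono}
The function $t\mapsto\lambda(g_t)$ is nondecreasing. If $G_0$ is non-abelian, then $\lambda(g_t)\ge\lambda(g)+t/4$.
\end{corollary}

\section{Equivariant reduction to the orbit space}

In this section $G_0=T$ is a torus, and $\pi:M^\circ\to Y=M^\circ/G$ is the projection. We give $Y$ its effective orbifold structure. The set $M\setminus M^\circ$ is a finite union of closed submanifolds of codimension at least two. Write $\pi_*dv_g=V\,dv_{\bar g}$.

\subsection{Proof of Theorem \ref{thm:red}}\

\step{Step 1.} The limit of $S_t$.

Near a point of $M^\circ$, choose coordinates $(y,\vartheta)$ in which $X_a=\partial_{\vartheta^a}$ and $y$ is an orbifold chart of $Y$. Then
\[
g_t=\bar g+(K_t)_{ab}(d\vartheta^a+A^a)(d\vartheta^b+A^b),\qquad K_t=(K_0^{-1}+t)^{-1}.
\]
Here the matrix $K_0$ and the one-forms $A^a$ involve only $y$, and $V$ is a constant multiple of $\sqrt{\det K_0}$. In the coordinates $(y,\vartheta')$ with $\vartheta'=\vartheta/\sqrt t$, the metrics $g_t$ converge smoothly to $\bar g+|d\vartheta'|^2$. Up to additive constants, $f_t\to-\log V$. With Proposition \ref{prop:mono}, we get
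\[
R_g\le S_t\nearrow S_\infty:=R_{\bar g}-4V^{-1/2}\Delta_{\bar g}V^{1/2}\qquad\text{on }M^\circ.
\]
(The inequality $R_g\le S_\infty$ also follows from Lott's submersion formula \cite{Lo}.) By \eqref{eq:ground}, every invariant $u$ with compact support in $M^\circ$ satisfies
\begin{equation}\label{eq:quot}
Q_{\bar g}(V^{1/2}u)=\int_M\bigl(4|\nabla u|^2+S_\infty u^2\bigr)dv_g\ge Q_g(u).
\end{equation}

\step{Step 2.} The limit of $\lambda(g_t)$.

By \eqref{eq:ray} and \eqref{eq:quot}, $\ell:=\lim\lambda(g_t)\le\lambda(\bar g)$. Since $S_t\ge R_g$, the positive minimizers in \eqref{eq:ray} are bounded in $H^1(M,g)$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to an invariant $u\ge0$ of unit norm. Monotonicity of $S_t$ gives $\int(4|\nabla u|^2+S_tu^2)\le\ell$ for every fixed $t$. Monotone convergence gives the same for $t=\infty$. In particular $S_\infty u^2$ is integrable.

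Logarithmic cutoffs provide invariant functions $\chi_i:M\to[0,1]$, compactly supported in $M^\circ$, with $\chi_i\to1$ almost everywhere and $\int|\nabla\chi_i|^2\to0$. Insert $\chi_i\min(u,j)$ in \eqref{eq:quot}, and let first $i$ and then $j$ tend to infinity. Dominated convergence yields $\lambda(\bar g)\le\ell$.

\step{Step 3.} The homotopy equivalences.

By Step 2, $\Metq(M,G)$ is the increasing union of the open sets $\{g:\lambda(g_t)>0\}$. The Cheeger deformation preserves $\bar g$, and it preserves $\Met_\lambda(M,G)$ by Corollary \ref{cor:mono}. It pushes each compact subset of $\Metq(M,G)$ into $\Met_\lambda(M,G)$ in finite time. So the inclusion of these spaces is a homotopy equivalence, and Lemma \ref{lem:conf} gives the first assertion.

The inverse metric $\bar g^{-1}$ is the restriction of $g^{-1}$ to the covectors that annihilate the orbits. Consequently,
\begin{equation}\label{eq:fibre}
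\text{if $\bar g=\bar g'$, then $\bigl((1-s)g^{-1}+sg'^{-1}\bigr)^{-1}$ has quotient $\bar g$ for $0\le s\le1$.}
\end{equation}
Suppose $M^\circ=M$, and fix $g_*\in\Met(M,G)$. The map $g\mapsto\bar g$ has the section $h\mapsto g_*+\pi^*(h-\bar g_*)$. By \eqref{eq:fibre} it is a homotopy equivalence $\Metq(M,G)\to\Met_\lambda(Y)$. Now apply Lemma \ref{lem:conf} to $Y$. \qed

\subsection{Fixed sets of codimension two}

Such a fixed set gives $Y$ a boundary with a Dirichlet condition. As in Gromov's $h$-principle for open manifolds and in \cite{BH}, we push this boundary inward.

\begin{proposition}\label{prop:codim2}
If a circle in $T$ has a fixed component $F$ of codimension two, then $\Met_{\PSC}(M,G)$ is contractible.
\end{proposition}

\begin{proof}
The submanifold $F$ is $T$-invariant, so it has finitely many $G$-translates. Distinct translates meet in lower dimension. Choose $x\in F$ that lies on no other translate and is principal for the action of the stabilizer of $F$ on $F$. The slice at $x$ is $\R^2\oplus\R^l$, where $G_x$ acts through $SO(2)$ or $O(2)$ on $\R^2$ and trivially on $\R^l$.

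Thus $M/G$ has a half-space chart $\{(r,y):r\ge0\}$ at $x$, whose interior consists of principal orbits. Let $\bar Y$ be the union of $Y$ and this chart. Each $\bar g$ extends smoothly to $\bar Y$, continuously in $g$. Indeed, along the half-slice $\{(x_1,0,y):x_1\ge0\}$ we have $dr=dx_1$, and $\bar g^{-1}$ is the restriction of $g^{-1}$ to the span of $dx_1$ and $dy$.

Let $(g_s)_{s\in S^m}$ be a family in $\Met_\lambda(M,G)$. We allow $m=-1$, with $S^{-1}=\emptyset$. By Theorem \ref{thm:red} and Lemma \ref{lem:conf}, it suffices to extend the family over a disk in $\Metq(M,G)$. First extend it over $D^{m+1}$ in the convex set $\Met(M,G)$. Measure volume with a fixed metric. By the Sobolev inequality, there is $\epsilon>0$ such that $Q_{g_s}\ge1$ on every open set of volume less than $\epsilon$, for all $s\in D^{m+1}$.

The principal orbits have full measure and form a connected manifold $Y_{\rm pr}\subset Y$. Choose a finite disjoint union $Z\subset Y_{\rm pr}$ of closed coordinate balls such that $M\setminus\pi^{-1}(Z)$ has volume less than $\epsilon$. Let $e_t:\bar Y\to\bar Y$ be the forward flow of $b\,\partial_r$, where $b\ge0$ is compactly supported in the half-space chart and $b(0)>0$. The image of $e_1$ misses a nonempty open set. A compactly supported diffeomorphism $\Psi$ of $Y_{\rm pr}$ carries $Z$ into that set.

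The embeddings $\iota_t=\Psi^{-1}e_t\Psi$ are the identity outside a compact set $E\subset\bar Y$. They satisfy $\iota_0=\mathrm{id}$, $\iota_t(Y)\subset Y$ and $\iota_1(Y)\cap Z=\emptyset$. By domain monotonicity and \eqref{eq:quot},
\[
\lambda(\iota_t^*\bar g_s)\ge\lambda(g_s),\qquad\lambda(\iota_1^*\bar g_s)\ge1.
\]
Hence $\lambda(\iota_t^*\bar g_s)$ has a positive lower bound as $(s,t)$ ranges over the disk
\[
(S^m\times[0,1])\cup(D^{m+1}\times\{1\}).
\]
Apply Lemma \ref{lem:germ} to this family, with $P=E\cap\partial\bar Y$ and replacement metrics $\bar g_s$. For the resulting cutoff $\chi$, the tensors $k_{s,t}=(1-\chi)(\iota_t^*\bar g_s-\bar g_s)$ are supported in a fixed compact subset of $Y$, and $\lambda(\bar g_s+k_{s,t})>0$. Since $k_{s,0}=0$, the metrics $g_s+\pi^*k_{s,t}$ are the required extension.
\end{proof}

\section{Equivariant sliding process}

In this section $G_0=T$ is a torus, and no circle in $T$ has a fixed component of codimension two. Put $\Gamma=G/T$, $B=M/T$ and $B^\circ=M^\circ/T$. Here $\pi$ and $\bar g$ refer to the quotient $B^\circ$. This does not change $\lambda(\bar g)$, by Theorem \ref{thm:red} applied to both $G$ and $T$.

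\begin{lemma}\label{lem:slice}
If $\dim B\le2$, then $M^\circ=M$. If $\dim B=3$, then $B\setminus B^\circ$ is finite. At each of these orbits the slice is $\C^2$, and the isotropy group in $T$ acts as
\[
H=\{(t_1,t_2)\in U(1)^2:t_1^q=t_2^p\}\qquad\text{for some integers }p,q\ge1.
\]
\end{lemma}

\begin{proof}
Let $H\subset T$ be an isotropy group of dimension $j\ge1$. It acts trivially along the orbit, hence faithfully on the slice. Under $H_0$ the slice splits as $\C^k\oplus\R^l$, with $k\ge j$ nonzero weights. If $k=j$, some circle rotates only one factor, which is excluded. So $\dim B=2k+l-j\ge j+2$.

If $\dim B=3$, this forces $j=1$, $k=2$ and $l=0$. Choose the complex structure so that both weights are positive. The abelian group $H$ commutes with it and is therefore diagonalizable. A closed one-dimensional subgroup of $U(1)^2$ is the kernel of a character, which gives the stated form.
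\end{proof}

Write $S^2(p,q)$ for the sphere with cone points of orders $p$ and $q$. This section proves the following.

\begin{proposition}\label{prop:isol}
Suppose that $M$ is orientable, that $\dim B=3$, and that no isotropy group of $T$ is isomorphic to $\Z_2\times\Z_2$. If $B^\circ$ contains no non-separating suborbifold $S^2(p,q)$ with $1\le p<q$, then $\Met_{\PSC}(M,G)$ is empty or contractible.
\end{proposition}

We assume these hypotheses from now on. The finite isotropy groups of $T$ are abelian subgroups of $SO(3)$, so they are cyclic. The singular set of $B^\circ$ therefore consists of disjoint circles and open arcs. We call the arcs \textbf{edges}, and label each circle or edge by the order of its isotropy group. The points of $B\setminus B^\circ$ are the \textbf{vertices}. In dimension four this is Fintushel's description of the orbit space \cite{Fi}.

Theorem \ref{thm:CL} enters through the next lemma.

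\begin{lemma}\label{lem:good}
Let a finite group $\Gamma$ act on a closed connected three-orbifold $O$ that has no bad two-suborbifold. Then $\Met_{\PSC}(O,\Gamma)\simeq\Met_\lambda(O,\Gamma)$ is empty or contractible.
\end{lemma}

\begin{proof}
A compact three-orbifold without bad two-suborbifolds is finitely covered by a manifold \cite[Corollary 1.3]{BLP}. Passing to a further cover, we can write $O/\Gamma=X/\Gamma'$, where $X$ is a closed connected orientable manifold and $\Gamma'$ is finite. Apply Theorem \ref{thm:CL} and Lemma \ref{lem:conf}.
\end{proof}

\subsection{Model metrics at a vertex}

On $\R^3$ we use cylindrical coordinates $(r,z,\theta)$ and write $(r,z)=(\rho\sin\varphi,\rho\cos\varphi)$. Let $dx$ and $\Delta_3$ be the Euclidean measure and Laplacian, and let $\Delta_2=\partial_r^2+\partial_z^2$. We use Brill's form \cite{Br} of an axisymmetric metric,
\[
h[\alpha]=e^{2\alpha}(dr^2+dz^2)+r^2d\theta^2,\qquad\alpha=\alpha(r,z).
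\]
Along a part of the axis with label $p$, the orbifold chart is $(re^{i\theta/p},z)$. The metric $h[\alpha]$ is smooth there if $\alpha$ is smooth in $(r^2,z)$ and equals $\log p$ on the axis. Its scalar curvature is $-2e^{-2\alpha}\Delta_2\alpha$. For $h=e^{2\psi}h[\alpha]$ with $\psi=\psi(r,z)$, the conformal change formula gives
\begin{equation}\label{eq:brill}
\begin{gathered}
Q_h(e^{-\psi/2}w)=\int\Bigl(4w_r^2+4w_z^2+\frac{4e^{2\alpha}}{r^2}w_\theta^2+Ww^2\Bigr)dx,\\
W=-2\Delta_2\alpha-2\Delta_3\psi-|\nabla\psi|^2.
\end{gathered}
\end{equation}

At a vertex, identify $\C^2/H$ with $\R^3$ by
\[
r=2|\xi_1||\xi_2|,\qquad z=|\xi_1|^2-|\xi_2|^2,\qquad\theta=q\arg\xi_1-p\arg\xi_2.
\]
Then $\rho=|\xi|^2$, the positive half-axis has label $p$, and the negative one has label $q$. Since $|d\theta|^2=q^2|\xi_1|^{-2}+p^2|\xi_2|^{-2}$, the quotient of the Euclidean metric is
\[
\gamma_1=\frac{h[\log N]}{4\rho N^2},\qquad N^2=p^2\cos^2\frac\varphi2+q^2\sin^2\frac\varphi2.
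\]
The stabilizer of the vertex in $\Gamma$ acts by isometries of this cone. These are orthogonal maps of $\R^3$ that preserve the labels. We choose the coordinates at the different vertices equivariantly.

We also need a second model. Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. For small $\varepsilon>0$ put
\[
\sigma(\varphi)=\zeta(\varphi/\varepsilon)\,\varphi/\pi\quad(0\le\varphi\le\pi/2),\qquad\sigma(\pi-\varphi)=1-\sigma(\varphi).
\]
We shall require twice that $\varepsilon$ be small, each time in terms of the labels only. The error $e=\sigma(\varphi)-\varphi/\pi$ is supported in $\{r\le\varepsilon\rho\}$ and satisfies
\begin{equation}\label{eq:e}
|e|+r|\nabla e|+r^2|\Delta_2e|\le Cr/\rho,
\end{equation}
with $C$ independent of $\varepsilon$. Also,
\begin{equation}\label{eq:small}
\bigl\|(\sin\varphi)^{-1}\mathbf 1_{\{\sin\varphi\le\varepsilon\}}\bigr\|_{L^{3/2}(S^2)}\le C\varepsilon^{1/3}.
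\end{equation}
The second model is $\gamma_0=h[\alpha_0]$, where $\alpha_0=\log p+\sigma(\varphi)\log(q/p)$.

To interpolate between the models, let $\beta:\R\to[0,1]$ be a smooth function of $t=\log\rho$. Set $\gamma_\beta=e^{2\psi}h[\alpha]$, where
\[
\alpha=(1-\beta)\alpha_0+\beta\log N,\qquad\psi=-\beta\log(2N)-\frac12\int_0^t\beta.
\]
The constants $\beta=0$ and $\beta=1$ give $\gamma_0$ and $\gamma_1$. Every $\gamma_\beta$ is invariant under the stabilizer of the vertex.

\begin{lemma}\label{lem:cone}
If $\varepsilon$ is small, there are $c,\epsilon_0>0$ such that $|\beta'|+|\beta''|\le\epsilon_0$ implies
\[
Q_{\gamma_\beta}\ge c\bigl(1+|\nabla\log\rho|^2_{\gamma_\beta}\bigr)\qquad\text{on }\{0<\rho<1\}.
\]
\end{lemma}

We call such a function $\beta$ \textbf{slow}.

\begin{proof}
For a constant $\beta=b$, the potential in \eqref{eq:brill} has the form $\rho^{-2}U_b(\varphi)$, and it is concave in $b$. For general $\beta$, we have $\rho^2W=U_{\beta(t)}+O(\epsilon_0)$. Let $\mu_b$ be the lowest eigenvalue of $-4\Delta_{S^2}+U_b$. It is concave in $b$ as well. For each fixed $\theta$, use this eigenvalue in the variable $\varphi$, and Hardy's inequality $4\int w_\rho^2\rho^2d\rho\ge\int w^2d\rho$ in the variable $\rho$. This gives
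\[
Q_{\gamma_\beta}(e^{-\psi/2}w)\ge\bigl(1+\min(\mu_0,\mu_1)-O(\epsilon_0)\bigr)\int\rho^{-2}w^2dx.
\]

By \eqref{eq:e}, \eqref{eq:small} and the Sobolev inequality on $S^2$, we have $\mu_0>-1$ for small $\varepsilon$. The metric $\gamma_1$ is a cone with radial distance $\rho^{1/2}$, and $R_{\gamma_1}\ge0$ by O'Neill's formula. Hardy's inequality on this cone gives $Q_{\gamma_1}\ge\rho^{-1}$, that is,
\[
Q_{\gamma_1}(e^{-\psi/2}w)\ge\frac14\int\rho^{-2}w^2dx.
\]
Test this with $w=w_1(\rho)w_2(\varphi)$, where $w_1$ is nearly optimal in Hardy's inequality. We obtain $1+\mu_1\ge\frac14$.

Finally, let $v=e^{-\psi/2}w$. Then $|\nabla\log\rho|^2v^2dv_{\gamma_\beta}=\rho^{-2}w^2dx$. For $\rho<1$ we also have $v^2dv_{\gamma_\beta}=e^{2\psi+2\alpha}w^2dx\le C\rho^{-1}w^2dx$. The lemma follows.
\end{proof}

\subsection{Sliding the vertices}

\begin{definition}
A family of $\Gamma$-invariant metrics on $B^\circ$ is \textbf{admissible} if $\lambda$ has a positive lower bound on it, and all its members equal $\gamma_0$ on one punctured neighborhood of the vertices.
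\end{definition}

\begin{proposition}\label{prop:slide}
If $\varepsilon$ is small, every admissible family $(h_s)_{s\in S^m}$, $m\ge0$, extends to an admissible family over $D^{m+1}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Chains and the orbifold $O$.

At most two edge ends meet at a vertex. So the union of the singular set and the vertices is a disjoint union of points, closed arcs and circles. Each of these points and arcs is called a \textbf{chain} with base label $p=1$. On a circle that contains a vertex, let $p$ be the least label, and delete the edges labelled $p$. The remaining points and closed arcs are chains with base label $p$. Every vertex lies on exactly one chain, and the labels of the edges in a chain exceed its base label.

Let $I$ be a chain that is not a point. Along each of its edges, with label $q$, take Fermi coordinates for one fixed member of the family. Let $qz$ be arclength, let $qr$ be the distance from the edge, and let $\theta/q$ be the angle in a parallel frame. Near the ends of the edge, the metric is $q^2(dr^2+dz^2)+r^2d\theta^2$ close to the axis. There the Fermi and vertex coordinates differ only by $z\mapsto\pm z+\text{const}$ and $\theta\mapsto\pm\theta+\text{const}$.

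Since $I$ is an arc, these coordinates can be matched. They identify a neighborhood of $I$ with a neighborhood of a segment of the $z$-axis centered at $0$. The stabilizer of $I$ acts by maps $(r,z,\theta)\mapsto(r,\pm z,\pm\theta+\text{const})$. If $I$ is a point, we keep the vertex coordinates. The constructions below respect the stabilizer and are transported to the other chains by $\Gamma$.

Let $O$ be the closed orbifold obtained from $B$ by giving the whole axis the base label near each chain. The group $\Gamma$ acts on $O$. The singular set of $O$ is a link with a constant label on each component. A bad two-suborbifold would thus be some $S^2(p,q)$ with $p<q$. It would meet a component of the link exactly once, so it would be non-separating. Each chain can be shrunk along the axis by an isotopy of $O$, so the sphere could be moved off the chains into $B^\circ$. This is excluded. Hence Lemma \ref{lem:good} applies to $O$.

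\step{Step 2.} Metrics with displaced vertices.

Let $\mathbf z_*$ list the positions of the $k$ vertices of a chain $I$. Let $a_*(z)$ equal $\log(q/p)$ on each edge of $I$ with label $q$, and $0$ off $I$. For positions $\mathbf z=(z_1<\dots<z_k)$ in $I$, let $a=a_{\mathbf z}$ be the step function with the same successive values and with jumps at the $z_j$. We also allow $a=0$, with no vertices. Moving the vertices and relabelling the axis by $pe^{a}$ gives an orbifold $B^\circ[a]$. Thus $B^\circ[a_*]=B^\circ$, and the choice with no vertices gives $O$.

Put $b_j=a(z_j-)-a(z_j+)$, and let $(\rho_j,\varphi_j)$ be polar coordinates centered at $z_j$. Define
\[
\cH[a]=\frac r\pi\int\frac{a(y)\,dy}{r^2+(z-y)^2}=\sum_jb_j\frac{\varphi_j}\pi,
\qquad\tH[a]=\sum_jb_j\sigma(\varphi_j).
\]
Then $\Delta_2\cH[a]=0$. The metric $h[\log p+\tH[a]]$ is smooth for the orbifold structure of $B^\circ[a]$, and it equals $\gamma_0$ near the vertices.

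Apply Lemma \ref{lem:germ}, taking for $P$ the chains with small neighborhoods of the vertices removed. After an admissible homotopy, we may assume that
\[
h_s=h[\log p+\tH[a_*]]\qquad\text{on }I_{d_0}
\]
for all $s$ and some $d_0<1/3$. Here $I_d$ is the Euclidean $d$-neighborhood of $I$.

Let $0<\delta<d_0/4$. Mollifying $|x|^{-2}$ on $\R^4$ with a radial kernel gives a smooth superharmonic function $\Theta(|x|)$. It satisfies $0<\Theta\le|x|^{-2}$, with equality for $|x|\ge\delta$. Set
\[
\Phi_a(r,z)=\frac1\pi\int(a_*-a)(y)\,\Theta\Bigl(\sqrt{r^2+(z-y)^2}\Bigr)dy.
\]
Choose a cutoff $\chi(r,z)$ that is even in $z$, equals $1$ on $I_\delta$, is supported in $I_{3\delta}$, and satisfies $|\nabla^i\chi|\le C\delta^{-i}$ for $i\le2$. For $\nu>0$, define
\begin{equation}\label{eq:alpha}
\alpha[a]=\log p+\tH[a_*]+\chi\cdot\bigl(\tH[a]-\tH[a_*]+r\zeta(r/\nu)\Phi_a\bigr).
\end{equation}
This equals $\log p+\tH[a]$ near the axis, and $\log p+\tH[a_*]$ outside $I_{3\delta}$. Replacing $h_s$ by $h[\alpha[a]]$ on $I_{d_0}$ therefore defines a metric $h_s[a]$ on $B^\circ[a]$. It equals $\gamma_0$ near the vertices, and $h_s[a_*]=h_s$.

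\begin{claim}
We have $|\alpha[a]|\le C$, where $C$ depends only on the labels. If $\varepsilon$ is small in terms of the labels, then for every $\delta$ there is $\nu>0$ such that
\begin{equation}\label{eq:coer}
Q_{h[\alpha[a]]}(v)\ge2\int(v_r^2+v_z^2)\,dx\qquad\text{whenever }\|(a-a_*)_+\|_{L^1}\le\nu.
\end{equation}
\end{claim}

The first assertion follows from $|r\Phi_a|\le\sup|a_*-a|$. For the second, given an axisymmetric function $U$, let $\|U\|_*$ be the best constant in
\[
\int|U|v^2dx\le\|U\|_*\int(v_r^2+v_z^2)\,dx.
\]
Since $\theta$ is only a parameter here, it suffices to test axisymmetric $v$. By \eqref{eq:brill}, we need to show $\|(\Delta_2\alpha[a])_+\|_*\le1$. The Sobolev inequality gives $\|U\|_*\le C\|U\|_{L^{3/2}(\R^3)}$. The Sobolev inequality on spheres, \eqref{eq:small} and Hardy's inequality give
\begin{equation}\label{eq:star}
\bigl\|(r\rho)^{-1}\mathbf 1_{\{r\le\varepsilon\rho\}}\bigr\|_*\le C\varepsilon^{1/3}.
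\end{equation}

Write $E[a]=\tH[a]-\cH[a]$. The function $\cH[a]-\cH[a_*]+r\Phi_a$ vanishes outside $I_\delta$, so \eqref{eq:alpha} becomes
\[
\alpha[a]=\log p+\cH[a]+A_1+A_2+A_3,
\]
where
\[
A_1=(1-\chi)E[a_*]+\chi E[a],\qquad A_2=r\Phi_a,\qquad A_3=\chi\,r\bigl(\zeta(r/\nu)-1\bigr)\Phi_a.
\]
We estimate the three terms.
\begin{enumerate}[label=(\roman*)]
\item Since $r\le3\delta$ on the support of $\chi$, we have $|\nabla^i\chi|\le Cr^{-i}$. By \eqref{eq:e}, $|\Delta_2A_1|$ is at most $C\sum(r\rho_j)^{-1}\mathbf 1_{\{r\le\varepsilon\rho_j\}}$, summed over the vertices of $a$ and $a_*$. So \eqref{eq:star} gives $\|\Delta_2A_1\|_*\le C\varepsilon^{1/3}$, with $C$ depending only on the labels.
\item We have $\Delta_2A_2=r(\partial_r^2+\frac2r\partial_r+\partial_z^2)\Phi_a$. The operator in parentheses is the Laplacian of $\R^3\times\R$, and $\Theta$ is superharmonic. Hence $\Delta_2A_2\le C_\delta\|(a-a_*)_+\|_{L^1}\mathbf 1_{I_\delta}$, and $\|(\Delta_2A_2)_+\|_*\le C_\delta\nu$.
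\item The function $\Delta_2A_3$ is bounded by $C_\delta/\nu$ and supported in $I_{3\delta}\cap\{r\le\nu\}$. Its $L^{3/2}$ norm is thus at most $C_\delta\nu^{1/3}$.
\end{enumerate}
Choosing first $\varepsilon$ and then $\nu$ proves the claim.

Let $d$ be the Euclidean distance to $I$. Put $\tau=\log|\log d|-\log|\log d_0|$ on each $I_{d_0}$, and $\tau=0$ elsewhere. Since $d\ge r$, the claim and the inequality
\begin{equation}\label{eq:loghardy}
\int_0^1\frac{v^2}{r^2\log^2r}\,r\,dr\le4\int_0^1v_r^2\,r\,dr\qquad(v=0\text{ near }r=1)
\end{equation}
show that $h_s[a]$ satisfies (ii) and (iii) of Lemma \ref{lem:loc}, with constants independent of $\delta$. Let $L$ be the constant of that lemma for $\lambda_0=\inf_s\lambda(h_s)$. Now fix $\delta$ so small that $\tau>L$ on $I_{3\delta}$, and fix $\nu$ as in the claim. On $\{\tau<L\}$ we have $h_s[a]=h_s$, so (i) holds too. We obtain $\lambda_1>0$ such that
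\begin{equation}\label{eq:pos}
\lambda(h_s[a])\ge\lambda_1\qquad\text{whenever }\|(a-a_*)_+\|_{L^1}\le\nu\text{ on every chain.}
\end{equation}

\step{Step 3.} Shrinking the chains.

For the moment, allow the positions $z_j$ to coincide. Start from $\mathbf z_*$. Take all maximal intervals on which $a$ equals its essential maximum almost everywhere. Contract them linearly and simultaneously to their midpoints, carrying along the $z_j$ that they contain. The adjacent values are smaller, so $a$ does not increase almost everywhere. Repeat this. Since $a_*>0$ on every edge of $I$, after finitely many rounds all the $z_j$ coincide. Then move their common position to $0$.

This path satisfies $a\le a_*$ and respects any reflection symmetry of the chain. For $\eta>0$, replace each $\mathbf z$ on it by $(1-\eta)\mathbf z+\eta\mathbf z_*$. We get a path of strictly increasing positions from $\mathbf z_*$ to $\eta\mathbf z_*$, along which $\|(a-a_*)_+\|_{L^1}\le C\eta$. For small $\eta$, \eqref{eq:pos} holds along this path. Write $a_\eta=a_*(\cdot/\eta)$ for its endpoint.

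The motion of the vertices is induced by a $\Gamma$-invariant time-dependent vector field $b(r,z)\partial_z$ supported in the sets $I_{d_0}$. We take $b$ independent of $r$ near the axis and constant near each moving vertex. The flow gives equivariant orbifold diffeomorphisms $B^\circ\to B^\circ[a]$ that are translations near the vertices. Pulling back $h_s[a]$ gives an admissible homotopy. It remains to extend the family $h_s[a_\eta]$ admissibly over $D^{m+1}$, on $B^\circ[a_\eta]$, for some small $\eta$.

\step{Step 4.} Filling the sphere.

Let $k_s$ be the metric $h_s[0]$ on $O$. By \eqref{eq:pos}, $k_s\in\Met_\lambda(O,\Gamma)$. By Lemma \ref{lem:good}, this family extends over $D^{m+1}$ in $\Met_\lambda(O,\Gamma)$.

For $s\in S^m$, we have $k_s=h[\alpha[0]]=h[\log p]$ near the center of each chain. Apply Lemma \ref{lem:germ} with $P$ the set of centers. We may then assume that these equalities hold on a ball $\{\rho<\rho_1\}$ for all $s\in D^{m+1}$, without changing the family over $S^m$. Define
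\[
k_s^\eta=k_s+h[\alpha[a_\eta]]-h[\alpha[0]]\qquad\text{on }B^\circ[a_\eta].
\]
For $s\in S^m$, this is $h_s[a_\eta]$. For every $s$, it equals $h[\alpha[a_\eta]]$ on $\{\rho<\rho_1\}$.

Put $\tau=\log(\rho_1/\rho)$ on these balls and $\tau=0$ elsewhere. By the claim and Hardy's inequality, (ii) and (iii) of Lemma \ref{lem:loc} hold with constants independent of small $\eta$. Let $L$ be the resulting constant for $\lambda_0=\frac12\min_s\lambda(k_s)$. On $\{\tau\le L\}$, the function $\alpha[a_\eta]-\alpha[0]$ vanishes on a fixed neighborhood of the axis for small $\eta$. It tends to zero smoothly there as $\eta\to0$, because $\sum b_j=0$ and $\|a_\eta\|_{L^1}\to0$.

So for small $\eta$, every $k_s^\eta$ is a metric and satisfies (i) as well. By Lemma \ref{lem:loc}, $(k_s^\eta)$ is the required admissible family.
\end{proof}

\subsection{Proof of Proposition \ref{prop:isol}}

Let $(g_s)_{s\in S^m}$, $m\ge0$, be a family in $\Met_\lambda(M,G)$. It suffices to show that it is null-homotopic in $\Metq(M,G)$.

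Choose $g_*\in\Met(M,G)$ as follows. Near each singular orbit, in a tube $G\times_{G_x}\C^2$, let it be induced by a bi-invariant metric on $G$ and the Euclidean metric. Then $\bar g_*=\gamma_1$ near the vertices. By Lemma \ref{lem:germ}, we may assume that $g_s=g_*$ on a fixed neighborhood of $M\setminus M^\circ$. The metrics $h_s=\bar g_s$ then equal $\gamma_1$ on some set $\{\rho<\rho_0\}$ with $\rho_0<1$, and $\lambda(h_s)\ge\lambda(g_s)$.

Let $h_s^\beta$ be obtained from $h_s$ by replacing $\gamma_1$ with $\gamma_\beta$ at every vertex. Apply Lemmas \ref{lem:cone} and \ref{lem:loc} with $\tau=\log_+(\rho_0/\rho)$. They give $t_0<\log\rho_0$ and a uniform positive lower bound for $\lambda(h_s^\beta)$, valid for all slow $\beta$ that equal $1$ on $[t_0,\infty)$. Choose such a function $\beta_1$ that vanishes near $-\infty$.

Near the vertices, $\gamma_{\beta_1}$ is a constant multiple of $\gamma_0$, with the same constant at every vertex. After rescaling, Proposition \ref{prop:slide} extends $h_s^{\beta_1}$ over $D^{m+1}$. The extension equals $\gamma_{\beta_1}$ near the vertices, and $\lambda$ has a positive lower bound on it.

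Now apply Lemmas \ref{lem:cone} and \ref{lem:loc} to this extension. Take a slow $\beta_2$ that agrees with $\beta_1$ on $[t_1,\infty)$ and equals $1$ near $-\infty$. If $t_1<t_0$ is sufficiently negative, replacing $\gamma_{\beta_1}$ by $\gamma_{\beta_2}$ keeps $\lambda$ positive on the whole disk. Attach to this disk the homotopy $h_s^{1-u+u\beta_2}$, $0\le u\le1$.

We obtain a null-homotopy of $(h_s)$ through $\Gamma$-invariant metrics $h$ with $\lambda(h)>0$. Each $h$ equals $\kappa\gamma_1$ on a fixed neighborhood of the vertices, where the constant $\kappa>0$ varies continuously. The metrics
\[
\kappa g_*+\pi^*(h-\kappa\bar g_*)
\]
are smooth on $M$ and lift this null-homotopy to $\Metq(M,G)$. By \eqref{eq:fibre}, their boundary family is homotopic to $(g_s)$ in that space. \qed

\section{Equivariant contractibility}

\subsection{Proof of Theorem \ref{thm:main}}\

\step{Case 1.} $G_0$ is non-abelian.

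Put $t(g)=4\max(0,1-\lambda(g))$. By Corollary \ref{cor:mono}, $g\mapsto g_{t(g)}$ maps the convex set $\Met(M,G)$ continuously into $\Met_\lambda(M,G)$. Its restriction to $\Met_\lambda(M,G)$ is homotopic to the identity through the maps $g\mapsto g_{s\,t(g)}$, $0\le s\le1$. Hence $\Met_\lambda(M,G)$ is contractible, and by Lemma \ref{lem:conf} so is $\Met_{\PSC}(M,G)$. This proves (1).

\step{Case 2.} $G_0$ is a torus, and some circle has a fixed component of codimension two.

This is Proposition \ref{prop:codim2}. With Case 1, it proves (2).

\step{Case 3.} $G_0$ is a torus, and there is no such circle.

Put $Y=M/G$. In (3a) we have $M^\circ=M$, by Lemma \ref{lem:slice}. If $\dim Y\le1$, then $\lambda(\bar g)=0$ for all $g$, so the space is empty by Theorem \ref{thm:red}.

If $\dim Y=2$, the space is homotopy equivalent to $\Met_{\PSC}(Y)$. Suppose that this is nonempty. By Gauss--Bonnet, the Gauss curvature $K_h$ of every metric $h$ on $Y$ has positive average $\bar K_h$. Let $\psi_h$ be the solution of $\Delta\psi_h=K_h-\bar K_h$ with mean zero. The curvature of $e^{2s\psi_h}h$ has the sign of $(1-s)K_h+s\bar K_h$. Contractibility follows as in Case 1.

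In (3b), the good orbifold $Y$ has no bad two-suborbifold. So Theorem \ref{thm:red} and Lemma \ref{lem:good} apply.

In (3c), a non-separating $S^2(p,q)\subset B^\circ$ would lift to a closed two-sided non-separating hypersurface of $M$. This contradicts $b_1(M)=0$. So Proposition \ref{prop:isol} applies. \qed

\subsection{Proof of Theorem \ref{thm:four}}

By Theorem \ref{thm:main} (1), (2) and (3a), we may assume that $G_0$ is a circle with no fixed component of codimension two. Its finite subgroups are cyclic.

Suppose that $B^\circ$ contains a non-separating $S^2(p,q)$ with $p<q$. Its preimage in $M$ is a non-separating Seifert manifold, which is a union of two solid tori. The Euler number is a sum of two reduced fractions with denominators $p$ and $q$, so it is nonzero. The preimage is therefore a lens space, contrary to the hypothesis. Hence Proposition \ref{prop:isol} applies. \qed

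\appendix
\section{Equivariant deformations of metrics with \texorpdfstring{$\lambda>0$}{positive lambda}}

\subsection{Conformal deformation}

For manifolds without a group action, the next lemma is the case $\gamma=4$ of \cite[Theorem A(1)]{AFH}. The proof is a variant of theirs.

\begin{lemma}\label{lem:conf}
Let a compact Lie group $G$ act on a closed connected orbifold $Y$ of dimension $n\ge2$. Then $\Met_{\PSC}(Y,G)\hookrightarrow\Met_\lambda(Y,G)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $e^\psi$ be the normalized positive first eigenfunction of $-4\Delta_h+R_h$. It is invariant and depends continuously on $h$. Put $h_s=e^{4s\psi/(n-1)}h$, $w=e^{b\psi}$ and $\kappa=\frac{n-2}{n-1}$. Suppose $s,b\ge0$ and $c=s+b\le1$. Then
\begin{align*}
e^{\frac{4s\psi}{n-1}}\Bigl(R_{h_s}-\frac{4\Delta_{h_s}w}{w}\Bigr)
&=R_h-4c\Delta\psi-4(\kappa s^2+2\kappa sb+b^2)|\nabla\psi|^2\\
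&\ge R_h-4c\bigl(\Delta\psi+|\nabla\psi|^2\bigr)=(1-c)R_h+c\lambda(h).
\end{align*}
Take $b=1-s$ and use \eqref{eq:ground}. This shows that the homotopy $h_s$, $0\le s\le1$, preserves $\Met_\lambda$ and ends in $\Met_{\PSC}$. Taking $b=0$ shows that it preserves $\Met_{\PSC}$.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{lem:loc}
Given $\lambda_0,c,C>0$, there are $L,\lambda_1>0$ with the following property. Let $(Y,h)$ be a Riemannian orbifold. Let $\tau:Y\to[0,\infty]$ be continuous, finite almost everywhere, and locally Lipschitz where finite. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Q_h\ge\lambda_0$ on $\{\tau<L\}$;
\item $Q_h\ge c(1+|\nabla\tau|^2)$ on $\{\tau>0\}$;
\item $|\nabla\tau|\le C$ on $\{\tau\le2\}$.
\end{enumerate}
Then $\lambda(h)\ge\lambda_1$.
\end{lemma}

\begin{proof}
Put $W=1+|\nabla\tau|^2$, and assume $L>3$. We use the IMS localization identity
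\[
Q_h(v)=Q_h(v\cos\omega)+Q_h(v\sin\omega)-4\int|\nabla\omega|^2v^2.
\]
First let $\omega$ be the function of $\tau$ that rises linearly from $0$ to $\pi/2$ on $[1,2]$ and is constant on either side. We get $Q_h\ge cW-C'$ on $Y$, where $C'=c(1+C^2)+\pi^2C^2$. A convex combination with (i) gives $Q_h\ge c'W$ on $\{\tau<L\}$, where $c'=c\lambda_0/(\lambda_0+C')$.

Now let $\omega$ rise on $[1,L-1]$ instead. We get $Q_h\ge c'W-\pi^2(L-2)^{-2}|\nabla\tau|^2$ on $Y$. Choose $L$ with $\pi^2(L-2)^{-2}\le c'$, and put $\lambda_1=c'$.
\end{proof}

\subsection{Replacing germs of metrics}

The last lemma changes a metric arbitrarily near a set of codimension two or near the boundary. It is related in spirit to the drawstrings of Kazaras--Xu \cite{KX}.

\begin{lemma}\label{lem:germ}
Let $\bar Y$ be an orbifold with interior $Y$ and possibly with a smooth boundary, on which a compact Lie group acts. Let $P$ be a compact invariant set contained either in $\partial\bar Y$ or in a suborbifold of $Y$ of codimension at least two. Let $(h_s)$ be a family of invariant metrics on $\bar Y$ with $\inf_s\lambda(h_s|_Y)>0$. Let $(k_s)$ be a family of invariant metrics on a neighborhood of $P$.

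Then there is a smooth invariant function $\chi:\bar Y\to[0,1]$, equal to $1$ near $P$ and supported in any prescribed neighborhood of $P$, such that
\[
\inf_{s,\ 0\le u\le1}\lambda\bigl((h_s+u\chi(k_s-h_s))|_Y\bigr)>0.
\]
\end{lemma}

\begin{proof}
Distances and derivatives refer to a fixed invariant background metric. Let $d$ be the distance to $P$, and put $\Omega=(d|\log d|)^{-1}$. For small $d_0$, every $v$ with compact support in $Y\cap\{d<d_0\}$ satisfies
\begin{equation}\label{eq:hardyP}
\int(1+\Omega^2)v^2\le C\int|\nabla v|^2.
\end{equation}
To see this, apply in charts either \eqref{eq:loghardy} in two normal directions, or Hardy's inequality on a half-line. A partition of unity introduces an error $C\int v^2$. This is absorbed because $\Omega\to\infty$ as $d\to0$. The constant in \eqref{eq:hardyP} does not grow when $d_0$ decreases.

Suppose $|\nabla\chi|\le\epsilon\Omega$. The metrics $h=h_s+u\chi(k_s-h_s)$ are uniformly equivalent to the background metric near $P$, and $|\nabla h|\le C(1+\epsilon\Omega)$. Scalar curvature is linear in $\nabla^2h$ and quadratic in $\nabla h$. So one integration by parts gives
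\[
\Bigl|\int R_hv^2dv_h\Bigr|\le C\int\bigl(|\nabla h||v||\nabla v|+(1+|\nabla h|^2)v^2\bigr).
\]
Thus $Q_h(v)\ge c\int|\nabla v|^2-C\int(1+\epsilon^2\Omega^2)v^2$. Fix $\epsilon$ and $d_0$ small. Then \eqref{eq:hardyP} gives $Q_h\ge c'(1+\Omega^2)$ on $Y\cap\{d<d_0\}$, independently of $s$, $u$ and $\chi$.

Put $\tau=\log|\log d|-\log|\log d_0|$ on $\{d<d_0\}$, and $\tau=0$ elsewhere. Since $|\nabla\tau|\le\Omega$ on $\{d<d_0\}$, conditions (ii) and (iii) of Lemma \ref{lem:loc} hold uniformly. Let $L$ be the resulting constant for $\lambda_0=\inf_s\lambda(h_s|_Y)$.

For large $L'>L$, smooth the function $\min\bigl(1,\frac\epsilon2(\tau-L')_+\bigr)$ and average it over the group. This gives a cutoff $\chi$ that equals $1$ near $P$ and satisfies $|\nabla\chi|\le\epsilon\Omega$. Its support lies in $\{\tau>L\}$ and in the prescribed neighborhood. Then $h=h_s$ on $\{\tau<L\}$, so (i) holds and Lemma \ref{lem:loc} applies.
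\end{proof}

\end{document}
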